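\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{titlesec}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\titleformat{\section}{\normalfont\large\bfseries\centering}{\thesection.}{0.35em}{}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\GG}{\mathcal G}
\newcommand{\Xb}{\overline X}
\newcommand{\Xt}{\widetilde X}
\newcommand{\Zt}{\widetilde Z}
\newcommand{\ddb}{i\partial\bar\partial}
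\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Exc}{Exc}
\numberwithin{equation}{section}

\title{The Shafarevich conjecture for compactifications\\ of Picard modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The toroidal compactification of a Picard modular variety was known to have Stein universal cover at sufficiently deep level. At a given neat level, however, it may contain rational curves. We prove that, outside a finite set of imaginary quadratic fields independent of the dimension, the universal cover is holomorphically convex at every neat level, as the Shafarevich conjecture predicts. For the same varieties we determine the algebraic and analytic exceptional loci.

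Neatness cannot be weakened to torsion-freeness. In every dimension $n\geq2$, and over infinitely many fields, we construct torsion-free congruence ball quotients whose smooth projective compactifications violate the Shafarevich conjecture. In dimension two the universal cover contains an infinite chain of rational curves.
\end{abstract}

\section*{Introduction}

Let $X=\Gamma\backslash\B^n$, with $n\geq2$, be a Picard modular variety over an imaginary quadratic field $E$ of discriminant $-\Delta$. When $\Gamma$ is neat, adding a disjoint union $D$ of abelian varieties gives the smooth projective toroidal compactification $\Xb$. We write $\Xt$ for the universal cover of $\Xb$.

The Shafarevich conjecture asserts that the universal cover of a smooth projective variety is holomorphically convex. Eyssidieux, Katzarkov, Pantev and Ramachandran proved it when the fundamental group is linear over $\C$ \cite{EKPR}. The simplest possible obstruction is an infinite connected chain of compact curves in the cover; see \cite{Napier,BK}. The group $\pi_1(\Xb)$ is the quotient of $\Gamma$ by its vertical translations and comes with no evident faithful representation. Hummel and Schroeder showed that $\Xb$ is aspherical once $\Gamma$ is replaced by a deep enough subgroup \cite{HS}. After such a replacement, Eyssidieux proved the Shafarevich conjecture for $n=2$ \cite{Eys}, and Sarem proved in every dimension that $\Xt$ is Stein \cite{Sarem}.

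These results do not descend to $\Xb$, because the coverings involved ramify along $D$. Indeed, Memariansorkhabi and Yeung \cite{MY} recently found smooth rational curves on $\Xb$, at neat level, in every dimension and over infinitely many fields. For their varieties $\Xt$ is not Stein, and one must ask whether the lifts of these curves destroy holomorphic convexity. We show that they do not.

\begin{maintheorem}\label{thm:convex}
There is an absolute constant $\Delta_0$ with the following property. Let $X=\Gamma\backslash\B^n$, $n\geq2$, be a Picard modular variety over a field with $\Delta\geq\Delta_0$. Suppose that $\Gamma$ is neat or, more generally, torsion-free with unipotent cusp stabilizers. Then $\Xt$ is holomorphically convex. Its irreducible compact analytic subsets of positive dimension are the lifts of the rational curves of $\Xb$, and these are smooth and pairwise disjoint. In particular, $\Xt$ is Stein if and only if $\Xb$ contains no rational curve.
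\end{maintheorem}

There is no hypothesis on the cusp depth, and $\Gamma$ need not be a congruence subgroup. The hypothesis on the cusp stabilizers is essential. Enlarging a neat lattice by index two, without introducing torsion, can make the conjecture false:

\begin{maintheorem}\label{thm:counter}
For every $n\geq2$ and every sufficiently large prime $p\equiv1\pmod4$, there is a torsion-free congruence Picard modular lattice $\Gamma$ over $\Q(i\sqrt p)$ such that no smooth projective variety birational to $\Gamma\backslash\B^n$ has holomorphically convex universal cover. For $n=2$, the universal cover of a smooth compactification of $\Gamma\backslash\B^2$ contains an infinite connected chain of rational curves.
\end{maintheorem}

We make no priority claim for the failure of the conjecture among arbitrary projective varieties. The content of Theorem~\ref{thm:counter} is that it already fails for complex hyperbolic manifolds given by explicit congruence conditions.

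Recall that $\Exc_{\mathrm{alg}}(\Xb)$ is the Zariski closure of the union of the positive-dimensional subvarieties that are not of general type, and that $\Exc_{\mathrm{ent}}(\Xb)$ is defined in the same way from the entire curves. Both loci lie in $D$ if the uniform cusp depth exceeds $4\pi$ \cite{Nadel,BT,Mem}, and the curves of \cite{MY} show that this fails in general. The functions constructed for Theorem~\ref{thm:convex} identify both loci at every level.

\begin{maintheorem}\label{thm:exc}
Under the hypotheses of Theorem~\ref{thm:convex},
\[
\Exc_{\mathrm{alg}}(\Xb)=\Exc_{\mathrm{ent}}(\Xb)=D\cup C_1\cup\dots\cup C_k,\qquad k\geq0,
\]
where the $C_j$ are pairwise disjoint smooth curves of genus at most one, transverse to $D$, and each $C_j\cap X$ is a totally geodesic modular curve.
\end{maintheorem}

For surfaces of general type, the properness of $\Exc_{\mathrm{ent}}$ has just been proved by Guo, Hou and Xie \cite{GHX}. For $\Exc_{\mathrm{alg}}$ and varieties of general type of any dimension, a proof has been announced by OpenAI; see \cite[Theorem~3.4]{CFTTWY}. Those statements do not identify the loci.

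Our results leave open the finitely many fields with $\Delta<\Delta_0$, as well as the nonarithmetic lattices. We have not computed $\Delta_0$.

\subsection*{Strategy of proof}
Suitably normalized isotropic vectors at three cusps have Gram determinant in $\sqrt\Delta\,\Z$. If $\Delta$ is large, three mutually close cusps therefore lie on one complex geodesic. Thus the cusps fail to be deep only along certain modular curves, and these curves are very far from each other. In the ball, their lifts and the horoballs form well-separated quasiconvex trees.

We apply Dehn filling to the stabilizers of these trees, in place of the cusp groups. It follows that $\Xt$ is a Gromov hyperbolic space once neighborhoods of the filled trees are collapsed. We approximate distance functions on this space by plurisubharmonic functions on $\Xt$, and combine them with plurisubharmonic exhaustions of the collapsed pieces. This gives Theorems~\ref{thm:convex} and~\ref{thm:exc}.

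In the neat case, two lifted rational curves of a tree are always separated by a noncompact lift of a component of $D$. For Theorem~\ref{thm:counter} we adjoin a parabolic element with rotational part $-1$. Some boundary components become Kummer varieties and lift to compact sets, while the tree stays infinite.

\subsection*{Organization of the paper}
Section~\ref{sec:cusps} contains the arithmetic, and Section~\ref{sec:group} the Dehn filling. The plurisubharmonic functions are built in Sections~\ref{sec:thin} and~\ref{sec:global}. Theorems~\ref{thm:convex} and~\ref{thm:exc} are proved in Section~\ref{sec:convex}, and Theorem~\ref{thm:counter} in Section~\ref{sec:counter}, which uses only the first two sections.

\section*{Notation and conventions}

Let $V=E^{n+1}$ carry a Hermitian form $\ip{\cdot}{\cdot}$ of signature $(1,n)$, linear in the first variable. The ball $\B$ is the set of positive lines in $V\otimes_E\C$. On a negative definite subspace we put $|y|^2=-\ip yy$. A \emph{Picard modular lattice} over $E$ is a subgroup $\Gamma\subset\PU(1,n)$ commensurable with the image of $\U(L)$, for an $\OO_E$-lattice $L\subset V$. Throughout, $\Gamma$ is torsion-free. A \emph{cusp} is an $E$-rational isotropic line $e$, not taken modulo $\Gamma$, and $\Gamma_e$ is its stabilizer.

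A plane $W$ of signature $(1,1)$ defines a \emph{complex line} in $\B$, also denoted by $W$. We write $e\in W$ if the plane contains $e$, and $\pi_W$ for the orthogonal projection. For unit vectors $x,y$, the metric is normalized by
\[
\cosh\dist(x,y)=|\ip xy|,\qquad \sinh\dist(x,W)=|x-\pi_Wx|.
\]
Its curvature is at most $-1$. The invariant K\"ahler form $\omega=-\frac12\ddb\log\ip xx$ equals $\ddb\log\cosh\dist(\cdot,y)$ for every $y$. We abbreviate plurisubharmonic to psh.

We fix a sufficiently large absolute constant $S$ and put
\[
s_0=1000S,\qquad \rho=3s_0,\qquad c_0=4e^{4\rho},\qquad \Delta_0=c_0^{10}.
\]
We assume $\Delta\geq\Delta_0$. The symbol $O(1)$ denotes a quantity bounded independently of $n$, $E$, $\Gamma$ \emph{and} $S$.

Two standard facts about an $O(1)$-hyperbolic geodesic space will be used; see \cite[Chapter~III.H]{BH}.
\begin{itemize}
\item[(H1)] If the Gromov products $(y_{j-1}|y_{j+1})_{y_j}$ are $O(1)$ and the distances $d(y_j,y_{j+1})$ are large enough, then $d(y_j,y_k)\geq|j-k|$, and the geodesic $[y_j,y_k]$ lies within $O(1)$ of the broken geodesic through the $y_l$.
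\item[(H2)] If $A$ is $O(1)$-quasiconvex, $z$ lies on a shortest geodesic from $x$ to $A$, and $d(x,y)\leq d(x,z)$, then $d(y,A)=d(y,z)+d(z,A)+O(1)$.
\end{itemize}

\section{Close cusps and modular curves}\label{sec:cusps}

In this section we show that close cusps occur only along widely separated modular curves.

The vertical translations in $\Gamma_e$ form an infinite cyclic group. Let $T_e$ be the unipotent matrix representing a generator. It is $E$-rational, since a power of it lies in $\U(L)$. A product of matrices $T_e^{\pm1}$ has determinant one and represents an element of $\Gamma$. Hence a power of it lies in $\U(L)$, and its trace lies in $\OO_E$. The $\Z$-span of these products is therefore a ring $\RR\subset\End_E(V)$ such that
\begin{equation}\label{eq:ring}
\text{$\RR$ is normalized by $\Gamma$, contains every $T_e$, and has traces in $\OO_E$.}
\end{equation}
We fix any ring with these properties.

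For $v$ spanning $e$, the real numbers $t$ with $it\ip{\cdot}{v}v\in\RR$ form a nonzero group. It is discrete, as one sees by multiplying by $T_{e'}-1$, for some $e'\neq e$, and taking traces. We choose a complex vector $v_e$ spanning $e$ for which this group is $\Z$, and put
\[
\nu_e=i\ip{\cdot}{v_e}v_e,\qquad c(e,e')=|\ip{v_e}{v_{e'}}|^2=-\tr(\nu_e\nu_{e'}).
\]
For $e\neq e'$, the number $c(e,e')$ is a positive integer. We may take $T_e=1+m_e\nu_e$ with $m_e$ a positive integer.

Define the height, the Busemann function and the horoball of $e$ by
\[
u_e(x)=\frac{\ip xx}{|\ip x{v_e}|^2},\qquad b_e=-\tfrac12\log u_e,\qquad H_e=\{u_e\geq1\}.
\]
If $x$ has components $\alpha v_e$ and $\beta v_{e'}$ in the plane spanned by $e$ and $e'$, then $\ip xx\leq2|\alpha\beta|\sqrt{c(e,e')}$. It follows that
\begin{equation}\label{eq:two}
u_eu_{e'}\leq4/c(e,e')\leq4 .
\end{equation}

Choose an isotropic $v'$ with $\ip{v'}{v_e}=1$, and write $x=v'+wv_e+\zeta$ with $\zeta\perp v_e,v'$. In these Siegel coordinates $u_e=2\operatorname{Re}w-|\zeta|^2$, the element $T_e$ adds $im_e$ to $w$, and the toroidal coordinate is $q=\exp(-2\pi w/m_e)$. A complex line $W$ through $e$ has equation $\zeta=\zeta_W$, and
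\begin{equation}\label{eq:line}
\sinh^2\dist(x,W)=\frac{|\zeta-\zeta_W|^2}{u_e(x)},\qquad
u_e(\pi_Wx)=u_e(x)+|\zeta-\zeta_W|^2=u_e(x)\cosh^2\dist(x,W).
\end{equation}

\begin{lemma}\label{lem:gram}
Let $W$ be spanned by cusps $e_1,e_2$, and let $e\notin W$ be a cusp. Then
\[
c(e_1,e_2)\,|v_e-\pi_Wv_e|^2\geq\sqrt\Delta .
\]
\end{lemma}

\begin{proof}
The left side is positive and is the Gram determinant of $v_{e_1},v_{e_2},v_e$. These vectors are isotropic, so the determinant also equals $2\operatorname{Re}\Pi$, where $\Pi=\ip{v_{e_1}}{v_e}\ip{v_e}{v_{e_2}}\ip{v_{e_2}}{v_{e_1}}$. Since $-i\Pi=\tr(\nu_{e_1}\nu_{e_2}\nu_e)\in\OO_E$, we have $2\operatorname{Re}\Pi\in\sqrt\Delta\,\Z$.
\end{proof}

Call a complex line \emph{tight} if it contains two distinct cusps with $c(e,e')\leq c_0$. Its stabilizer $\Gamma_W$ acts on it as a torsion-free lattice commensurable with $\SL_2(\Z)$.

\begin{proposition}\label{prop:sep}
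Let $W\neq W'$ be tight lines.
\begin{itemize}
\item[(a)] If $e\notin W$, then $b_e\geq2\log c_0$ on $W$.
\item[(b)] If $W$ and $W'$ share a cusp $e$, then $|\zeta_W-\zeta_{W'}|\geq c_0$ in the coordinates at $e$.
\item[(c)] If $x\in W'$ and $\dist(x,W)\leq2\rho$, then $W$ and $W'$ share a cusp $e$ with $u_e(x)>3$. In particular, $W$ and $W'$ are disjoint in $\B$.
\end{itemize}
\end{proposition}

\begin{proof}
For a unit vector $x\in W$, the reverse Cauchy--Schwarz inequality gives
\[
|\ip x{v_e}|^2\geq\ip{\pi_Wv_e}{\pi_Wv_e}=|v_e-\pi_Wv_e|^2\geq\sqrt\Delta/c_0\geq c_0^4 .
\]
This proves (a).

Next let $W'$ be spanned by $e_1,e_2$ with $c=c(e_1,e_2)\leq c_0$. Choose $E$-rational vectors $f_j\in e_j$ with $\nu_{e_1}f_2=f_1$. Then $\ip{f_2}{f_1}$ is purely imaginary. In this basis $\SL_2(\Z)$ therefore preserves the form on $W'$ and is transitive on its cusps. The maps $\nu_{e_1}$ and $\nu_{e_2}$ vanish on $W'^\perp$, and on $W'$ they are $E_{12}$ and $-cE_{21}$, where the $E_{jk}$ are the matrix units. Hence $\RR\supset c\Mat_2(\Z)$. For $g\in\SL_2(\Z)$, the matrices $cgE_{12}g^{-1}$ and $cgE_{21}g^{-1}$ are thus nonzero integer multiples of $\nu_{ge_1}$ and $\nu_{ge_2}$. Consequently
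\[
c(ge_1,ge_2)\leq c_0^2,\qquad u_{ge_1}(gx)\geq u_{e_1}(x)/c_0 .
\]
Also $u_{e_1}(\tau f_1+f_2)=2|\operatorname{Im}\tau|$. The standard fundamental domain of $\SL_2(\Z)$ then shows that every $x\in W'$ satisfies $b_e(x)\leq\frac12\log c_0$ for some $e\in W'$.

For (b), choose another cusp $e'\in W'$ with $c(e,e')\leq c_0^2$. Lemma~\ref{lem:gram} gives
\[
c(e,e')|\zeta_W-\zeta_{W'}|^2=|v_{e'}-\pi_Wv_{e'}|^2\geq c_0^4 .
\]
For (c), choose $e\in W'$ with $b_e(x)\leq\frac12\log c_0$. Since $\frac12\log c_0+2\rho<2\log c_0$, part (a) forces $e\in W$. By (b) and \eqref{eq:line}, $u_e(x)\geq c_0^2/\sinh^2(2\rho)>3$.
\end{proof}

The proof also shows that the tight lines form a locally finite family with finitely many $\Gamma$-orbits. Let $\TT$ be the union of all horoballs $H_e$ and all tight lines. Let $\GG$ be the bipartite graph whose vertices are the cusps and the tight lines, with an edge whenever $e\in W$. A component of $\GG$ determines a connected subset $P\subset\TT$, which we call a \emph{cluster}.

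\begin{lemma}\label{lem:tree}
The graph $\GG$ is a forest. Each cluster is $O(1)$-quasiconvex, and distinct clusters are at distance at least $2\rho$. An element of $\Gamma$ acting hyperbolically on a component of $\GG$ has translation length at least $1$ in $\B$.
\end{lemma}

\begin{proof}
The separation follows from \eqref{eq:two} and Proposition~\ref{prop:sep}(a),(c). Consider a path $\dots,e_{j-1},W_j,e_j,W_{j+1},\dots$ without backtracking. Choose $y_j$ within $O(1)$ of the three sides of the ideal triangle $e_{j-1}e_je_{j+1}$. It is within $O(1)$ of $W_j$ and of $W_{j+1}$, so \eqref{eq:line} and Proposition~\ref{prop:sep}(b) give $b_{e_j}(y_j)\leq-\log c_0+O(1)$. By \eqref{eq:two}, $b_{e_j}(y_{j\pm1})\geq\log c_0-O(1)$. Thus $y_{j\pm1}$ is far from $y_j$ and within $O(1)$ of the ray from $y_j$ to $e_{j\pm1}$. As $y_j$ is close to the side $e_{j-1}e_{j+1}$, the hypotheses of (H1) hold.

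A cycle in $\GG$ would give a periodic sequence $(y_j)$, contradicting (H1). Along the axis of a hyperbolic automorphism of $\GG$ we choose the $y_j$ equivariantly and obtain the last assertion. Finally, two points of $P$ are joined, within $O(1)$ of $P$, by one of these broken geodesics together with at most six geodesic segments. Hence $P$ is quasiconvex.
\end{proof}

\section{The fundamental group}\label{sec:group}

To include the lattices of Theorem~\ref{thm:counter}, we assume in this section only the following condition.
\begin{itemize}
\item[$(*)$] If $\Gamma_e$ is not unipotent, then the square of each of its elements is unipotent and translates $\zeta$ by a vector $\lambda$ with $\lambda=0$ or $|\lambda|\geq1$.
\end{itemize}
Put $N_e=\langle T_e\rangle$ if $\Gamma_e$ is unipotent, and $N_e=\Gamma_e$ otherwise. Let $N$ be the normal subgroup generated by all the $N_e$. For a cluster $P$, let $\Gamma_P$ be its stabilizer, $\GG_P$ its tree, and $N_P$ the group generated by the $N_e$ with $e$ a vertex of $\GG_P$.

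\begin{lemma}\label{lem:free}
For vertices $e$ and $W$ of $\GG_P$, one has $N_P\cap\Gamma_e=N_e$, and $N_P\cap\Gamma_W$ is generated by the parabolic elements of $\Gamma_W$. The graph $N_P\backslash\GG_P$ is a tree.
\end{lemma}

\begin{proof}
The action on $\GG_P$ presents $\Gamma_P$ as the fundamental group of a graph of groups. Each edge group $\Gamma_e\cap\Gamma_W$ lies in $N_e$, because a unipotent element preserving a line through $e$ is vertical. Therefore $\Gamma_P/N_P$ is the fundamental group of the same graph with trivial edge groups. Its vertex groups are the $\Gamma_e/N_e$ and the quotients of the $\Gamma_W$ by their parabolic elements. Vertex groups inject, which gives the first assertion. The second holds because $N_P$ is generated by elements fixing vertices.
\end{proof}

\begin{lemma}\label{lem:move}
For $1\neq\gamma\in N_P$ and $x\in\B$, one has $\dist(x,\gamma x)\geq\dist(x,P)-O(1)$.
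\end{lemma}

\begin{proof}
Suppose that $\gamma$ is parabolic. By Lemma~\ref{lem:tree} it fixes a vertex of $\GG_P$, so its fixed cusp $e$ belongs to $\GG_P$, and $\gamma\in N_e$. Thus $\gamma^2$ is a nontrivial power of $T_e$, or is unipotent with $|\lambda|\geq1$. In Siegel coordinates, $\ip{\gamma^2x}{x}$ has imaginary part a nonzero integer in the first case, and real part $u_e+|\lambda|^2/2$ in the second. Hence $\cosh\dist(x,\gamma^2x)\geq1/(2u_e(x))$, and $\dist(x,\gamma x)\geq b_e(x)-1$.

Suppose that $\gamma$ is loxodromic, with translation length $l$. If it fixes no vertex of $\GG_P$, then $l\geq1$. Otherwise it preserves a tight line $W$ and permutes the $\nu_e$ with $e\in W$. These span $\mathfrak{su}(W)$ over $\R$, and the trace form takes integer values on them, so they generate a lattice. Thus the adjoint trace $1+2\cosh2l$ is an integer, and $l>1/3$. The axis of $\gamma$ lies within $O(1)$ of $P$ by quasiconvexity. Let $r$ be the distance from $x$ to the axis. If $[x,\gamma x]$ comes within $r/2$ of the axis, its length is at least $r$. If not, projecting to the axis shows that its length is at least $l\cosh(r/2)\geq r-O(1)$.
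\end{proof}

Let $\widehat\B$ be the length space obtained from $\B$ by collapsing the closed $s_0$-neighborhood of each cluster to a point, called its \emph{apex}. Put $\Sigma=N\backslash\widehat\B$, and write $\hat d$ for both metrics. Distinct apices are at distance at least $4s_0$. Both spaces are geodesic. Indeed, $\Gamma$ is cocompact outside the open horoballs, so the distances between clusters, and those from a given point to the clusters, take finitely many values in each bounded interval.

\begin{proposition}\label{prop:fill}
The space $\Sigma$ is $O(1)$-hyperbolic, and $N\cap\Gamma_P=N_P$ for every cluster $P$. For $1\neq\gamma\in N$ and $x\in\B$,
\begin{equation}\label{eq:inj}
\dist(x,\gamma x)\geq\min\{4s_0,\ \dist(x,\TT)-O(1)\}.
\end{equation}
\end{proposition}

\begin{proof}
Coning off uniformly quasiconvex subsets of a hyperbolic space gives a hyperbolic space, with constant depending only on the hyperbolicity and quasiconvexity constants \cite[Proposition~2.6]{KR}. The $s_0$-neighborhoods of the clusters are $O(1)$-quasiconvex. Hence $\widehat\B$ is $\delta$-hyperbolic with $1\leq\delta=O(1)$.

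We use the rotating families of Dahmani, Guirardel and Osin. The equivariant family $(N_P)$ is \emph{very rotating} if the following holds: whenever $1\neq\gamma\in N_P$, the points $x,y$ are at distance between $20\delta$ and $40\delta$ from the apex $v$ of $P$, and $\hat d(\gamma x,y)\leq15\delta$, every geodesic from $x$ to $y$ contains $v$. In our situation, a shortest path from $\gamma x$ to $y$ meets no apex. If a geodesic from $x$ to $y$ avoided $v$, it would meet no apex either, and then $\dist(x,\gamma x)\leq95\delta$. This contradicts Lemma~\ref{lem:move}, so the family is very rotating.

For a very rotating family whose apices are separated by a sufficiently large absolute multiple of $\delta$, \cite[Theorem~5.3 and Proposition~5.28]{DGO} give two conclusions. The quotient by $N$ is $O(\delta)$-hyperbolic. Moreover, every element of $N$ lies in some $N_P$ or is loxodromic with an invariant geodesic through an apex. An element of the second kind moves every point by at least $4s_0$. Together with Lemma~\ref{lem:move}, this proves \eqref{eq:inj}.

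It remains to see that $1\neq\gamma\in N_P$ fixes no apex $v'\neq v$. If it did, a point at distance $S$ from $v$ on $[v,v']$ would be moved by $O(\delta)$, since geodesic bigons are thin. This again contradicts Lemma~\ref{lem:move}.
\end{proof}

\section{Neighborhoods of the boundary and the modular curves}\label{sec:thin}

In Sections~\ref{sec:thin}--\ref{sec:convex}, all cusp stabilizers are unipotent. The meridians of $D$ are the $T_e$, so $\pi_1(\Xb)=\Gamma/N$, and $\Xt$ is the union of $N\backslash\B$ and the preimage of $D$.

By Proposition~\ref{prop:sep}, the tight lines project to finitely many disjoint embedded curves. Their closures have equations $\zeta=\zeta_W$ near $D$, so they are smooth, disjoint and transverse to $D$. Let $Z$ be the union of $D$ and these closures, and let $\Zt\subset\Xt$ be its preimage. By Lemma~\ref{lem:free} and Proposition~\ref{prop:fill}, the connected components $\Zt_v$ of $\Zt$ correspond to the apices $v$ of $\Sigma$. Each is a tree of pieces. The pieces are copies of $\C^{n-1}$ and universal covers of the curves of $Z$, and adjacent pieces meet transversely at one point, called a \emph{junction}.

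We first construct a psh function with poles on $Z$ which behaves like the distance to $\TT$. As in \cite{BT}, the function $-\log u_e$ is replaced high in the cusp by one of linear growth.

\begin{lemma}\label{lem:Phi}
There is a $\Gamma$-invariant function $\Phi$, defined where $\dist(\cdot,\TT)<\rho-O(1)$, with the following properties.
\begin{itemize}
\item[(a)] It descends to a psh function near $Z$ which tends to $-\infty$ on $Z$ and is smooth and strictly psh off $Z$.
\item[(b)] $\max(\Phi,0)=\dist(\cdot,\TT)+O(1)$, and $\Phi$ takes the value $2s_0$.
\item[(c)] On $\{\Phi\geq0\}$, one has $|\nabla\Phi|=O(1)$ and $\omega\leq O(1)\,\ddb\Phi$.
\item[(d)] Near a smooth point of $Z$, take coordinates $(z',z'')$ with $Z=\{z''=0\}$. For small $\theta>0$, the Levi form of $e^{\theta\Phi}$ is at least a positive multiple of $|z''||dz|^2+|z''|^{-1}|dz''|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
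For a cusp $e$ and a tight line $W$, define open sets
\begin{align*}
V_e&=\{x: b_e(x)<\rho,\ u_e(\pi_{W'}x)>2\text{ for all tight }W'\ni e\},\\
V_W&=\{x:\dist(x,W)<\rho,\ u_{e'}(\pi_Wx)<3\text{ for all }e'\in W\}.
\end{align*}
If $x\in V_e\cap V_{e'}$ with $e\neq e'$, then \eqref{eq:two} shows that $e,e'$ span a tight line $W$, and \eqref{eq:two} fails at $\pi_Wx$. With Proposition~\ref{prop:sep}(a),(c), we see that two of these sets can meet only when they correspond to an edge of $\GG$.

Let $\sigma$ be the minimum of all the functions $\log\cosh\dist(\cdot,W)$ and $b_e+\frac12\log\frac52$. Then $\max(\sigma,0)=\dist(\cdot,\TT)+O(1)$. By \eqref{eq:line}, a point with $\sigma<\rho-1$ lies in the set $V_W$ or $V_e$ for which the minimum is attained. We take $\{\sigma<\rho-1\}$ as the domain of $\Phi$.

Fix smooth functions $h$ and $k$ on $(0,\infty)$ as follows. We require $h''>0$, $h'<-1/4$, and $h(u)=-\log u$ for $u\leq3$. We require $k(t)=\log t$ for $t\leq3$, and that $tk'(t)$ decrease, with slope at least $-1/8$, to the value $0$ for $t\geq12$. At a cusp $e$, put $\ell(\zeta)=k(|\zeta-\zeta_W|^2)$ if $|\zeta-\zeta_W|^2\leq12$ for some tight $W\ni e$, and $\ell=k(12)$ elsewhere. This is well defined by Proposition~\ref{prop:sep}(b). Set
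\[
\Phi=\log\sinh\dist(\cdot,W)\ \text{ on }V_W,\qquad 2\Phi=\ell(\zeta)+h(u_e)\ \text{ on }V_e .
\]
On $V_e\cap V_W$ we have $u_e+|\zeta-\zeta_W|^2<3$, so the formulas agree by \eqref{eq:line}.

On $V_W$ we have $\Phi=\log|x-\pi_Wx|-\frac12\log\ip xx$. Thus $\ddb\Phi\geq\omega$ and $|\nabla\Phi|=\coth\dist(\cdot,W)$. On $V_e$, write $u=u_e$ and $\beta=\ddb|\zeta|^2$. Then $\ddb\ell\geq-\beta/8$, and
\[
2\,\ddb\Phi\geq h''(u)\,i\partial u\wedge\bar\partial u+\tfrac12|h'(u)|\,\beta,\qquad
2\omega=u^{-2}\,i\partial u\wedge\bar\partial u+u^{-1}\beta .
\]
This proves (a). Where $\Phi\geq0$, we have $u=O(1)$ and $u\leq O(1)|\zeta-\zeta_W|^2$ for all tight $W\ni e$. Since $|\nabla\zeta|=O(\sqrt u)$ and $|\nabla u|=2u$, we obtain (c).

If $\sigma$ is attained by a line, the estimate in (b) is clear. Suppose it is attained by $e$. For $u\geq1$ both sides are $O(1)$. For $u\leq1$, all $|\zeta-\zeta_W|$ exceed $1$, so $\Phi=b_e+O(1)$. Descending from $e$ along a geodesic on which $\ell=k(12)$, we reach the value $2s_0$.

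For (d), note that $\ddb e^{\theta\Phi}=\theta e^{\theta\Phi}(\ddb\Phi+\theta\,i\partial\Phi\wedge\bar\partial\Phi)$. Near a point of $Z\cap X$, the function $\Phi$ is $\log|z''|$ plus a smooth strictly psh function. Near a smooth point of $Z$ on $D$, we take $z''=q$ and use $u=-\frac{m_e}{\pi}\log|q|-|\zeta|^2$ and $-\frac13\leq h'\leq-\frac14$. In both cases the form in parentheses dominates a positive multiple of $|dz|^2+|z''|^{-2}|dz''|^2$. For small $\theta$, the function $e^{\theta\Phi}$ dominates a positive multiple of $|z''|$.
\end{proof}

The set $\{\Phi\leq2s_0\}$ is a compact neighborhood of $Z$ in $\Xb$. Let $U_v\subset\Xt$ be the part of its preimage surrounding $\Zt_v$. The next lemma is in the spirit of the results of Napier and Col\c toiu on coverings of neighborhoods of curves \cite{Napier,Col}. Its constants may depend on $X$.

\begin{lemma}\label{lem:proper}
There is a continuous proper function $\varphi_v\colon U_v\to[0,\infty)$ which is psh in the interior, and strictly psh near every point of $\Zt_v$ not lying on a compact piece.
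\end{lemma}

\begin{proof}
Give each component of $Z$ a metric of constant curvature, and choose a root point in $\Zt_v$. On each piece let $r$ be the distance to the root, or to the junction leading to the root. Define $f$ on the piece to be a constant plus $\sqrt{1+r^2}-1$, $\log\cosh r$ or $0$, according as the piece is flat, hyperbolic or a sphere. Choose the constants so that $f$ is continuous on the tree. The derivatives of $f$ of orders $1$ to $3$ are uniformly bounded, and $f$ is strictly psh on each noncompact piece. Each passage through a copy of $\C^{n-1}$, away from the root, increases $f$ by at least a fixed amount, and each sphere has finitely many junctions. Hence $f$ is proper.

Cover $\{\Phi\leq2s_0\}$ by finitely many small polydiscs. Each is disjoint from $Z$, or is a product chart at a smooth point of $Z$, or is a chart $(q,\zeta)$ centered at a singular point of $Z$. We arrange that each singular point lies in the closure of only one chart. On each lift of a chart define a psh function $F_\alpha$. In the three cases, respectively, it is a constant value taken by $f$ at bounded distance, the function $f(z',0)$, or the function $f(q,0)+f(0,\zeta)-f(0,0)$. The stabilizer of $U_v$ acts properly and cocompactly on $U_v$ and on $\Zt_v$. The differences $F_\alpha-F_{\alpha'}$ are therefore uniformly bounded in $C^3$.

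Glue the $F_\alpha$ by a lifted partition of unity to obtain a proper function $F$, bounded below. In each chart, $F-F_\alpha$ is uniformly bounded in $C^3$, vanishes on $\Zt_v$, and vanishes identically in a fixed neighborhood of the junctions. Near the rest of $\Zt_v$, its second derivatives in $z'$ are at most a constant times $|z''|$. Its Levi form is thus bounded in absolute value by a constant times
\[
|z''||dz|^2+|dz||dz''|\leq2\bigl(|z''||dz|^2+|z''|^{-1}|dz''|^2\bigr).
\]
By Lemma~\ref{lem:Phi}(a),(d) and compactness, for small $\eta>0$ we have
\[
\ddb(\eta F+e^{\theta\Phi})\geq\eta\,\ddb F_\alpha+\tfrac12\ddb e^{\theta\Phi}
\]
in every chart. Take $\varphi_v=\eta F+e^{\theta\Phi}$ plus a constant.
\end{proof}

\section{Plurisubharmonic functions on the universal cover}\label{sec:global}

Put $s=\dist(\cdot,\TT)-s_0$, regarded as a continuous function on $\Xt$. The natural map $\Xt\to\Sigma$ collapses the components of $\{s\leq0\}$, and $s=\Phi-s_0+O(1)$ where $\Phi\geq0$. By \eqref{eq:inj}, the ball of radius $100S$ about a point with $s\geq-2S$ is isometric to a ball in $\B$.

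Let $A\subset\Sigma$ be a finite union of geodesic segments issuing from one point, possibly just that point. It is $O(1)$-quasiconvex. Define functions on $\Xt$ by
\[
d_A=\hat d(\cdot,A),\qquad d_A^-=d_A+\min(s,0).
\]

\begin{lemma}\label{lem:local}
There is a constant $1\leq\kappa=O(1)$ with the following property. If $s(x)\geq-2S$ and $d_A(x)\geq100S$, then the ball of radius $S$ about $x$ carries a smooth function $f$ with
\[
|f-d_A^-|\leq\kappa,\qquad|\nabla f|\leq\kappa,\qquad\ddb f\geq\omega/\kappa .
\]
\end{lemma}

\begin{proof}
Let $y$ range over this ball. Suppose first that $s(x)\geq5S$. Let $z$ be the point at distance $4S$ from $x$ on a shortest geodesic to $A$. A path from $y$ to $z$ through an apex has length at least $s(y)+s(z)\geq5S$, so $\hat d(y,z)=\dist(y,z)$. By (H2), we may take $f=d_A(z)+\log\cosh\dist(\cdot,z)$.

Now suppose that $s(x)<5S$, and let $v$ be the nearest apex. Let $z$ be the point at distance $20S$ from $v$ on a shortest geodesic from $v$ to $A$. A shortest path in $\Sigma$ from $y$ to $z$ either passes through $v$ or meets no apex. Hence (H2) gives
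\[
d_A^-(y)=d_A(z)+\min\{s(y)+20S,\ \dist(y,z)\}+O(1),
\]
where $\dist$ is measured in $N\backslash\B$. This holds also for $s(y)\leq0$, since then $\dist(y,z)\geq20S$. Put $f_1=d_A(z)+\Phi-s_0+20S$. If $\dist(x,z)\geq30S$, the first term realizes the minimum, and we take $f=f_1$, using Lemma~\ref{lem:Phi}(c). Otherwise $f_2=d_A(z)+\log\cosh\dist(\cdot,z)$ is smooth on the ball, and we take $f=-a^{-1}\log(e^{-af_1}+e^{-af_2})$. The form $\ddb f$ is a convex combination of $\ddb f_1$ and $\ddb f_2$, minus at most $a\,i\partial(f_1-f_2)\wedge\bar\partial(f_1-f_2)$. A small absolute constant $a>0$ gives the three estimates.
\end{proof}

\begin{proposition}\label{prop:psi}
There is a continuous psh function $\psi_A\geq0$ on $\Xt$, constant on each $\Zt_v$, with
\begin{equation}\label{eq:psi}
d_A-3S\leq\psi_A\leq\max\{200S,\ d_A+S\}.
\end{equation}
For small $a>0$, the bounded function $-e^{-a\psi_A}$ is psh, and it is strictly psh on $\{d_A>204S\}\setminus\Zt$.
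\end{proposition}

\begin{proof}
We take the maximum of a locally finite family of psh functions, each on its own domain. The first is the constant $200S$ on $\Xt$. Next, choose a maximal $1$-separated subset of $\{s\geq-2S,\ d_A\geq100S\}$. For each of its points $x$, with $f$ as in Lemma~\ref{lem:local}, take
\[
f_x=f-\frac1{2\kappa}\log\cosh\dist(x,\cdot)
\]
on the open ball of radius $S$ about $x$. It satisfies $\ddb f_x\geq\omega/(2\kappa)$. Finally, for each apex $v$, take
\[
g_v=\hat d(v,A)-2S+\tfrac12\log\bigl(1+e^{\Phi-s_0+2S}\bigr)\qquad\text{on }U_v\cap\{s<0\}.
\]

At every point $y$, some member of the family is defined and at least $d_A^-(y)-2\kappa$. We use the constant if $d_A(y)\leq200S$, a function $g_v$ if $s(y)\leq-2S$, and a function $f_x$ with $\dist(x,y)\leq1$ otherwise. On the other hand, near the boundaries of their domains,
\[
f_x\leq d_A^-+\kappa-\frac{S-2}{2\kappa},\qquad g_v\leq d_A^--S+O(1).
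\]
As $S$ is large, both right sides are less than $d_A^--3\kappa$. No member therefore attains the maximum near the boundary of its domain, and the maximum $\psi_A$ is continuous and psh. The bounds \eqref{eq:psi} follow from these estimates and from $g_v\geq d_A-2S$. On $\Zt_v$, only the constant and $g_v$ are defined, and both are constant there.

For small $a$, each $-e^{-af_x}$ is strictly psh, since $|\nabla f_x|=O(1)$. Write $-e^{-ag_v}=G(\Phi)$. Then $G'>0$ and $G''\geq-aG'$ everywhere, and $G''\geq0$ where $\Phi\leq0$. By Lemma~\ref{lem:Phi}(a),(c), $G(\Phi)$ is psh, and strictly so off $\Zt$. The last assertion follows, because the constant $200S$ does not attain the maximum where $d_A>204S$.
\end{proof}

By Lemma~\ref{lem:Phi}(b), the diameter of $\Sigma$ is at least $s_0-O(1)$. Every point of $\Sigma$ is thus at distance greater than $204S$ from some other point, which we may take as $A$. We obtain the following statement.
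\begin{itemize}
\item[(B)] For every $x\in\Xt\setminus\Zt$, there is a bounded continuous psh function on $\Xt$ which is strictly psh near $x$.
\end{itemize}

\section{Holomorphic convexity and the exceptional loci}\label{sec:convex}

We use two consequences of Narasimhan's solution of the Levi problem \cite{Nar}. The second follows from the Stein case by passing to the Remmert reduction. An open subset $M'\subset M$ is called \emph{Runge} if $\OO(M)$ is dense in $\OO(M')$.
\begin{itemize}
\item[(N1)] A complex manifold with a continuous exhaustion which is strictly psh outside a compact set is holomorphically convex.
\item[(N2)] If $M$ is holomorphically convex and $\chi$ is a continuous psh function on $M$, then $\{\chi<0\}$ is holomorphically convex and Runge in $M$, and it contains the $\OO(M)$-hull of each of its compact subsets.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
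Let $K\subset\Xt$ be compact. We first enclose $K$ in a relatively compact holomorphically convex open set. Choose $A$ with $d_A\leq1$ on $K$, and put $\psi=\psi_A$. Choose $t\in(200S,201S)$ different from the countably many values of $\psi$ on $\Zt$. By \eqref{eq:psi}, $\psi<t$ on $K$, and the set $M=\{\psi<t+1\}$ is contained in $\{d_A<205S\}$.

Only finitely many apices $v_1,\dots,v_m$ lie within $205S$ of $A$, since apices are $4s_0$-separated. A path of length less than $205S$ starting on $A$ either passes through one of them, or stays within hyperbolic distance $205S$ of the finitely many hyperbolic segments forming $A$. Hence there is a compact set $K'$ with
\[
M\subset K'\cup\bigcup_j\bigl(U_{v_j}\cap\{s\leq205S\}\bigr).
\]
Choose $b$ greater than every $\varphi_{v_j}$ on $K'\cap U_{v_j}$. On $M$, define $\varphi=\max(\varphi_{v_j},b)$ in $U_{v_j}$, and $\varphi=b$ elsewhere. This is a continuous psh function, and its sublevel sets are relatively compact in $\Xt$. Choose $t'$ greater than $b$ and than $\max_K\varphi$, and different from the values of $\varphi$ on the compact pieces of $\Zt$. Put
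\[
\chi=\max(\psi-t,\varphi-t'),\qquad\Omega=\{\chi<0\}\Subset M .
\]

At a point of $\partial\Omega\cap\Zt$, we have $\psi<t$ and $\varphi=t'$, and the point lies on no compact piece. By Lemma~\ref{lem:proper}, $\chi$ is strictly psh nearby. We cover the remaining compact part of $\partial\Omega$ by finitely many open sets on which functions from (B) are strictly psh. Adding these functions to $-\log(-\chi)$ gives an exhaustion of $\Omega$ as in (N1). Thus $\Omega\supset K$ is holomorphically convex.

Now exhaust $\Xt$ by such sets $\Omega_1\Subset\Omega_2\Subset\cdots$, with data $\psi_j,t_j,\varphi_j,t_j'$. For $k>j$, apply (N2) to $\psi_j-t_j$ on $\Omega_k$, and then to $\varphi_j-t_j'$ on $\Omega_k\cap\{\psi_j<t_j\}$. It follows that $\Omega_j$ is Runge in $\Omega_k$ and contains the $\OO(\Omega_k)$-hull of each compact $K\subset\Omega_j$. By successive approximation, every $\Omega_k$ is Runge in $\Xt$. The $\OO(\Xt)$-hull of $K$ therefore meets each $\Omega_k$ inside $\Omega_j$, and it is compact. This proves holomorphic convexity.

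By (B) and the maximum principle, an irreducible compact analytic subset of positive dimension lies in $\Zt$. It is then a spherical piece. These pieces are smooth and pairwise disjoint, and every rational curve of $\Xb$ lifts to one of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exc}]
An entire curve lifts to $\Xt$, and every bounded psh function is constant along the lift. By (B), the curve lies in $Z$.

Let $Y\not\subset Z$ be an irreducible subvariety and $Y'$ a projective resolution. By (B), the universal cover of $Y'$ carries a bounded psh function which is strictly psh on an open set. A projective manifold with this property is of general type \cite{BD}. Indeed, $L^2$ estimates give square-integrable canonical forms on the cover which generate $1$-jets at a point. Their Bergman kernel defines a semipositive singular metric on $K_{Y'}$ which is strictly positive on an open set.

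Both exceptional loci are therefore contained in $Z$. The components of $D$ and the curves of $Z$ of genus at most one belong to both. The curves of genus at least two are hyperbolic and of general type, so they contribute to neither.
\end{proof}

\section{Infinite chains and the counterexample}\label{sec:counter}

Let $p\equiv1\pmod4$ be a prime with $4p\geq\Delta_0$. Put $\varpi=i\sqrt p$ and $E=\Q(\varpi)$, so that $\OO_E=\Z[\varpi]$ and $\Delta=4p$. We use the Hermitian lattice of \cite{MY}. It has a basis $f_1,\dots,f_{n+1}$ with
\[
\ip{f_2}{f_1}=\varpi,\qquad\ip{f_1}{f_2}=-\varpi,\qquad\ip{f_j}{f_j}=-1\quad(j\geq3),
\]
all other products being zero. Call it $L$, and let
\[
L'=\{x\in L:\ip xL\subset\varpi\OO_E\}=\OO_Ef_1+\OO_Ef_2+\varpi L .
\]
For $m=2,4$, let $\Gamma_m$ consist of the elements of $\U(L)$ which are congruent to $1$ modulo $m$ and act trivially on $L/L'$. The group $\Gamma_4$ is neat, since no root of unity other than $1$ is congruent to $1$ modulo $4$. Define
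\[
g=\diag\left(\begin{pmatrix}1&2\\0&1\end{pmatrix},-I_{n-1}\right),\qquad\Gamma=\Gamma_4\cup g\Gamma_4 .
\]
Matrices congruent to $1$ modulo $2$ commute modulo $4$, and $g^2\in\Gamma_4$. Hence $\Gamma$ is a congruence subgroup normalized by $\Gamma_2$. We take $\RR=\End(L)$ in \eqref{eq:ring}.

\begin{lemma}\label{lem:screw}
The group $\Gamma$ is torsion-free, embeds in $\PU(1,n)$, and satisfies $(*)$. In suitable Siegel coordinates, each $\gamma\in\Gamma_e\setminus\Gamma_4$ has the form $(w,\zeta)\mapsto(w+it,-\zeta)$ with $t\neq0$.
\end{lemma}

\begin{proof}
Write $\gamma\in g\Gamma_4$ as $1+2a$, so that $a\equiv\diag(E_{12},I_{n-1})\pmod2$. If $\gamma$ had finite order, then $\gamma^2=1$ and $a^2+a=0$, which is false modulo $2$. Thus $\Gamma$ is torsion-free. In particular, it contains no nontrivial scalar.

Suppose that $\gamma\in g\Gamma_4$ fixes a cusp $e$. Then $\gamma^2\in\Gamma_4$ is unipotent, so $a$ has eigenvalues $0$ and $-1$. Reduction modulo $2$ shows that their multiplicities are $2$ and $n-1$, and that $a(a+1)^{n-1}\neq0$. Therefore $\gamma$ is a nontrivial unipotent on a nondegenerate plane, which must have signature $(1,1)$. It acts as $-1$ on the definite orthogonal complement. This gives the stated form and shows that $\gamma$ fixes $e$ pointwise.

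Choose $f\in L$ on the line $e$, with $f\notin\varpi L$. Since $\gamma f=f$ and $\gamma$ acts as $-1$ on the $\mathbb F_p$-vector space $L/L'$, we have $f\in L'$. The dual lattice satisfies $\varpi L^\vee\subset L$, so the ideal $\ip Lf$ is not divisible by $\varpi^2$. It thus has $\varpi$-adic valuation exactly one.

Let $\tau\in\Gamma_e$ be unipotent and translate $\zeta$ by $\lambda\neq0$. In Siegel coordinates,
\[
(\tau-1)^2=|\lambda|^2\ip{\cdot}{v_e}v_e=r\ip{\cdot}{f}f,\qquad r\in\Q .
\]
This endomorphism preserves $L$, so the $\varpi$-adic valuation of $r$ is at least $-1$. It is even, hence nonnegative. Therefore $(\tau-1)^2/\varpi\in\End(L)$. The normalization of $v_e$ now gives $|\lambda|^2\in\sqrt p\,\Z$, and $(*)$ follows.
\end{proof}

Call $e$ a \emph{screw cusp} if $\Gamma_e\not\subset\Gamma_4$. The element $g$ induces an involution of the toroidal compactification of $\Gamma_4\backslash\B$. It has no fixed point in the interior. By Lemma~\ref{lem:screw}, its fixed points lie over the screw cusps, where it has the local form $(q,\zeta)\mapsto(-q,-\zeta)$. Let $Y$ be the blowup of the quotient at its singular points. It is a smooth projective compactification of $\Gamma\backslash\B$. Its boundary over a screw cusp is connected, and is the union of a blown-up Kummer variety and exceptional divisors $\PP^{n-1}$. For $n=2$, all these components are rational curves.

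\begin{lemma}\label{lem:piY}
One has $\pi_1(Y)=\Gamma/N$.
\end{lemma}

\begin{proof}
The kernel of $\Gamma\to\pi_1(Y)$ is normally generated by the meridians of the boundary. At a unipotent cusp the meridian is $T_e$. At a screw cusp the meridians lie in $\Gamma_e=N_e$. Conversely, each $\gamma\in\Gamma_e\setminus\Gamma_4$ is represented by a loop in the image of its invariant complex line, arbitrarily high in the cusp. Such a loop lies in a simply connected neighborhood of an exceptional $\PP^{n-1}$. These elements generate $\Gamma_e$, so all of $\Gamma_e$ is killed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $e_0$ be the line of $f_1$, and let $W_0$ be the plane spanned by $f_1,f_2$. The cusp $e_0$ is a screw cusp, because $g$ fixes it. The line $W_0$ is tight, because $\RR$ contains $E_{12}$ and $E_{21}$. Its stabilizer contains the principal congruence subgroup of level $4$ in $\SL_2(\Z)$, whose modular curve has genus zero. Hence the closure of the image of $W_0$ in $Y$ is rational.

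Consider the elements $\gamma_1,\gamma_2\in\Gamma_2$ given by
\[
\gamma_1\colon f_1\mapsto f_1+2f_2,\qquad
\gamma_2\colon f_2\mapsto f_2+2\varpi f_1+2\varpi f_3,\quad f_3\mapsto f_3+2f_1,
\]
the other basis vectors being fixed. Then $\gamma_1$ preserves $W_0$, and $\gamma_2$ fixes $e_0$. Modulo $4$, the group $\Gamma$ preserves both $\OO_Ef_1$ and $\OO_Ef_1+\OO_Ef_2$. The element $\gamma_1$ moves the first, and $\gamma_2$ moves the second. Thus $e_0$ and $\gamma_1e_0$ are $\Gamma$-inequivalent cusps on $W_0$, while $W_0$ and $\gamma_2W_0$ are $\Gamma$-inequivalent lines through $e_0$.

Let $\GG'\subset\GG$ be the union of the $\Gamma_2$-translates of the edge $(e_0,W_0)$. Since $\Gamma_2$ normalizes $\Gamma$ and $\RR$, its vertices are screw cusps and tight lines with rational image, and each vertex has two $\Gamma$-inequivalent neighbors in $\GG'$. By Lemma~\ref{lem:free} and Proposition~\ref{prop:fill}, the graph $N\backslash\GG$ is a forest. The image of $\GG'$ is a subforest in which every vertex has at least two neighbors. It therefore contains an infinite path without repeated vertices.

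By Lemma~\ref{lem:piY}, the universal cover $\widetilde Y$ is a partial compactification of $N\backslash\B$. Each cusp on our path satisfies $\Gamma_e\subset N$, so it gives a compact connected lift of the corresponding boundary divisor. Distinct cusps on the path give disjoint lifts. Each line on the path gives a lift of a rational curve, meeting the two adjacent divisors. The union of these sets is connected and not relatively compact, and every holomorphic function on $\widetilde Y$ is constant on it. Hence $\widetilde Y$ is not holomorphically convex. For $n=2$, the union contains an infinite chain of rational curves.

Finally, a birational morphism of smooth projective varieties induces a proper modification of their universal covers. The two covers have the same holomorphic functions, so one is holomorphically convex exactly when the other is. Any smooth projective model of $\Gamma\backslash\B$ is dominated, together with $Y$, by a third. The conclusion therefore holds for every such model.
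\end{proof}

\begin{thebibliography}{CFTTWY26}

\bibitem[BT18]{BT}
B.~Bakker and J.~Tsimerman,
\emph{The Kodaira dimension of complex hyperbolic manifolds with cusps},
Compos. Math. \textbf{154} (2018), 549--564.

\bibitem[BK98]{BK}
F.~Bogomolov and L.~Katzarkov,
\emph{Complex projective surfaces and infinite groups},
Geom. Funct. Anal. \textbf{8} (1998), 243--272.

\bibitem[BD21]{BD}
S.~Boucksom and S.~Diverio,
\emph{A note on Lang's conjecture for quotients of bounded domains},
\'Epijournal G\'eom. Alg\'ebrique \textbf{5} (2021).

\bibitem[BH99]{BH}
M.~Bridson and A.~Haefliger,
\emph{Metric spaces of non-positive curvature},
Grundlehren Math. Wiss., vol.~319, Springer, Berlin, 1999.

\bibitem[Col93]{Col}
M.~Col\c toiu,
\emph{Coverings of $1$-convex manifolds with $1$-dimensional exceptional set},
Comment. Math. Helv. \textbf{68} (1993), 469--479.

\bibitem[CFTTWY26]{CFTTWY}
G.~Conant, J.~Freitag, C.~Terry, C.-M.~Tran, E.~Walsberg and J.~Ye,
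\emph{A new stable field},
arXiv:2612.31953 (2026).

\bibitem[DGO17]{DGO}
F.~Dahmani, V.~Guirardel and D.~Osin,
\emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces},
Mem. Amer. Math. Soc. \textbf{245} (2017), no.~1156.

\bibitem[Eys18]{Eys}
P.~Eyssidieux,
\emph{Orbifold K\"ahler groups related to arithmetic complex hyperbolic lattices},
arXiv:1805.00767 (2018).

\bibitem[EKPR12]{EKPR}
P.~Eyssidieux, L.~Katzarkov, T.~Pantev and M.~Ramachandran,
\emph{Linear Shafarevich conjecture},
Ann. of Math. (2) \textbf{176} (2012), 1545--1581.

\bibitem[GHX26]{GHX}
B.~Guo, L.~Hou and S.-Y.~Xie,
\emph{Entire curves on surfaces of log general type},
arXiv:2612.24584 (2026).

\bibitem[HS96]{HS}
C.~Hummel and V.~Schroeder,
\emph{Cusp closing in rank one symmetric spaces},
Invent. Math. \textbf{123} (1996), 283--307.

\bibitem[KR14]{KR}
I.~Kapovich and K.~Rafi,
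\emph{On hyperbolicity of free splitting and free factor complexes},
Groups Geom. Dyn. \textbf{8} (2014), 391--414.

\bibitem[Mem24]{Mem}
S.~Memariansorkhabi,
\emph{Positivity of the cotangent bundle of complex hyperbolic manifolds with cusps},
arXiv:2212.10816, version~3 (2024).

\bibitem[MY26]{MY}
S.~Memariansorkhabi and S.-K.~Yeung,
\emph{Rational curves on toroidal compactifications of Picard modular varieties},
arXiv:2610.12071 (2026).

\bibitem[Nad89]{Nadel}
A.~M. Nadel,
\emph{The nonexistence of certain level structures on abelian varieties over complex function fields},
Ann. of Math. (2) \textbf{129} (1989), 161--178.

\bibitem[Nap90]{Napier}
T.~Napier,
\emph{Convexity properties of coverings of smooth projective varieties},
Math. Ann. \textbf{286} (1990), 433--479.

\bibitem[Nar62]{Nar}
R.~Narasimhan,
\emph{The Levi problem for complex spaces II},
Math. Ann. \textbf{146} (1962), 195--216.

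\bibitem[Sar23]{Sarem}
W.~Sarem,
\emph{Curvature properties and Shafarevich conjecture for toroidal compactifications of ball quotients},
preprint (2023).

\end{thebibliography}
\end{document}
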